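\documentclass[preprint,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Existence, threshold and persistence of collective patterns
in a Kuramoto-Sivashinsky medium}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Sasa's model of collective patterns, in which the
Kuramoto-Sivashinsky equation on a ring of length $L$ is coupled, with
strength $\epsilon^2$, to an activator with diffusion constant $D$.
We determine the long-time state of the activator for every solution,
without a closure hypothesis. The result is uniform as
$\epsilon\to0$ with $\epsilon L$ fixed, and holds when the cubic
coefficient is a small but fixed multiple of $\epsilon^2$.
Saturated patterns exist and survive forever if
$D<(\epsilon L/2\pi)^2$, and are absent above this value.
Their profile is an explicit elliptic function.
Neither the profile nor the threshold involves the turbulent
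viscosity, contrary to the prediction of the self-consistent theory.
\end{abstract}

\pacs{05.45.-a, 47.52.+j, 47.54.-r}
\maketitle


A disordered flow often reveals a regular structure when it is
averaged over time. Faraday waves \cite{Gollub} and rotating
convection \cite{Ning} are well-known examples. The walls can be
responsible for such order, as simulations of the
Kuramoto-Sivashinsky (KS) equation on an interval have shown
\cite{Eguiluz,Sakaguchi}. It is harder to understand how order is
sustained when neither the equation nor the boundary condition
distinguishes one place from another.

Sasa \cite{Sasa} proposed a model for the latter situation, in which
the conservation law of the KS equation is weakly broken by a second
field. He observed averaged patterns numerically and named them
collective patterns. From a turbulent viscosity hypothesis and a
one-mode truncation he obtained a condition for their existence, and
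he conjectured that they persist in the limit of weak coupling.
To our knowledge, these statements have not been derived from the
equation of motion. A constant viscosity is also doubtful at large
scales, where KS turbulence is believed to behave like the noisy
Burgers equation \cite{Yakhot,Sneppen}.

A derivation requires control of the KS field in an arbitrarily large
system for an arbitrarily long time. The bounds of
Refs.~\cite{GO,Otto,GJO} have recently been sharpened to $O(L^{1/3})$
for the root mean square amplitude on a ring of length $L$
\cite{IKX}. On the line, the amplitude of finite-energy solutions is
$O((\log t)^{13})$ \cite{Li}. These bounds concern the unforced
equation and grow with $L$ or $t$, so they do not prevent the
fluctuations from destroying a pattern of fixed amplitude.

In this paper we prove that collective patterns emerge and persist in
Sasa's model, and we find their threshold. We first state the result.
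We then bound the response of the KS field to a force, and use this
bound to follow the slow dynamics for all time. Finally we discuss
infinite-time averages and identify the step at which the
self-consistent theory fails.


The model is
\begin{equation}
\begin{aligned}
\partial_t v+\partial_x(v^2+\partial_xv+\partial_x^3v)&=-bv-du,\\
\partial_t u-D\partial_x^2u&=au+cv-gu^3,
\end{aligned}
\label{model}
\end{equation}
with positive coefficients and period $L$. We write $\bar f$ for the
spatial mean, $\|f\|^2=\overline{f^2}$, and
$\langle f\rangle=T^{-1}\int_{T_0}^{T_0+T}f\,dt$.
Smooth initial data give smooth solutions for all $t>0$ by standard
parabolic theory, since $c\|v\|^2+d\|u\|^2$ grows at most
exponentially. After rescaling $u$ we may put
\begin{equation}
a=c=\epsilon^2,\qquad b=\beta\epsilon^2,\qquad
d=\beta\kappa\epsilon^2,\qquad g=\eta^2\epsilon^2 .
\end{equation}
We assume $1<\kappa<\beta$. This includes the values $\beta=2$,
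$\kappa=3/2$ of Ref.~\cite{Sasa}, where the simulations used
$\eta=1$. For these $\beta,\kappa$ and any $\eta$, the
self-consistent equation of Ref.~\cite{Sasa} admits a pattern only if
\begin{equation}
D<\frac{2-\sqrt3}{2}\,D_* ,
\label{old}
\end{equation}
where $D_*+1$ is the turbulent viscosity.

Let us introduce
\begin{equation}
X=\frac{2\pi x}{L},\quad \tau=\epsilon^2t,\quad
\mu=D\Bigl(\frac{2\pi}{\epsilon L}\Bigr)^2,\quad
U=\eta u,\quad Z=\eta(\bar v+\kappa\bar u),
\end{equation}
and the functionals
\begin{equation}
E[U]=\frac{\mu}{2}\|U_X\|^2-\frac12\|U\|^2
+\frac14\overline{U^4}+\frac\kappa2\bar U^2,
\qquad {\cal E}=E[U]+\frac{Z^2}{2\kappa}.
\end{equation}
Let $N\ge0$ be the largest integer with $N^2\mu<1$. We put $\phi_0=0$
and, for $1\le n\le N$,
\begin{equation}
\phi_n(X)=\sqrt{\frac{2m}{1+m}}\;
{\rm sn}\Bigl(\frac{X}{\sqrt{\mu(1+m)}}\Bigm|m\Bigr),
\qquad 4{\bf K}(m)\sqrt{\mu(1+m)}=\frac{2\pi}{n}.
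\label{profile}
\end{equation}
Here ${\bf K}$ is the complete elliptic integral, and the second
equation determines $m\in(0,1)$. The profile $\phi_n$ has zero mean
and $n$ wavelengths. We shall see that the levels $E_n=E[\phi_n]$
satisfy $E_1<\dots<E_N<E_0=0$.


Our main result is as follows.
{\it Fix $\beta$, $\kappa$ and $\mu>0$, with $\mu^{-1/2}$ not an
integer. There are positive constants $\eta_0$ and $C$, depending only
on these three numbers, with the following property. If $L\ge1$ and
$\epsilon^2L\le\eta\le\eta_0$, then for every smooth solution of
Eq.~(\ref{model}) there are an integer $n\in\{0,\dots,N\}$ and a time
$t_*$ such that
\begin{equation}
\min_\theta\|u(t)-\eta^{-1}\phi_n(X-\theta)\|\le C
\qquad\text{for all }t\ge t_* .
\label{res1}
\end{equation}
For all $T_0\ge t_*$ and $T\ge\epsilon^{-2}$,
\begin{equation}
\langle\|v\|^2\rangle\le C,\qquad
\min_\theta\|\langle u\rangle-\eta^{-1}\phi_n(X-\theta)\|
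\le C\epsilon^2T .
\label{res2}
\end{equation}
If ${\cal E}\le0$ and $\|v-\bar v\|\le1/\eta$ at $t=0$, then}
\begin{equation}
E_n\le{\cal E}(0)+C\eta^2 .
\label{res3}
\end{equation}

When $D$, $\epsilon L$ and $\eta\le\eta_0$ are fixed, the hypotheses
hold for all sufficiently small $\epsilon$. This is the limit in which
persistence was conjectured. The amplitude $\eta^{-1}=\sqrt{a/g}$ is
that at which the activator saturates, so Eq.~(\ref{res1}) gives the
pattern with a relative error $O(\eta)$.

For $\mu>1$ we have $N=0$, and no solution retains a saturated
pattern. For $\mu<1$, Eq.~(\ref{res3}) gives $n=1$ on an open set of
initial data around $U=\phi_1$, $Z=0$. Patterns also grow from a weak
seed. Take $u=A\cos X$ and any $v$ with $\bar v=0$ and
$\|v\|\le1/\eta$. Then
${\cal E}(0)=-(1-\mu)\eta^2A^2/4+3\eta^4A^4/32$.
For a sufficiently large constant $A$ and all small $\eta$,
Eq.~(\ref{res3}) forces $n\ge1$, so that a seed of order one is
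amplified to order $1/\eta$. The threshold for saturated patterns is
therefore
\begin{equation}
D_c=(\epsilon L/2\pi)^2 .
\label{new}
\end{equation}
Note that $\eta_0$ depends on $D$ only through $\mu$. Thus, for one
and the same $\eta$, patterns exist at every $D$ on a suitable ring,
and Eq.~(\ref{old}) is not a necessary condition for any finite $D_*$.


We now derive these statements, beginning with the KS field. Let $w$
be a smooth solution, with zero mean and period $L\ge1$, of
\begin{equation}
w_t+(w^2+w_x+w_{xxx})_x=r(x,t).
\label{forced}
\end{equation}
We claim that, with an absolute constant $C$,
\begin{equation}
\int_0^t\|w\|^2dt'\le
C\Bigl[1+L\|w(0)\|+\int_0^t(1+L^2\|r\|^2)\,dt'\Bigr].
\label{response}
\end{equation}
For $r=0$ this contains the $L$-independent bound on the mean energy
density expected from simulations (see Ref.~\cite{GJO}). Here it is a
tool, and what we need is its dependence on the force and the initial
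state. Like Refs.~\cite{GO,Li}, we regard the equation for a primitive
of $w$ as a perturbed Hamilton-Jacobi equation. The use of the
primitive as a multiplier to control $w^4$ appears in Ref.~\cite{GO},
and our weighted energy is an integral form of Bernstein's method for
gradient bounds.

Let $\Phi$ be the primitive of $r$ with zero mean, so that
$|\Phi|\le L\|r\|$. For a constant $K\ge1$, put
\begin{equation}
P=\Phi+K+1+2L^2\|r\|^2\ \ge\ K+L^2\|r\|^2 .
\end{equation}
Define a periodic function $f$ by
\begin{equation}
f_x=w,\qquad f_t+w^2+w_x+w_{xxx}=P,\qquad \min_xf(x,0)=M .
\label{height}
\end{equation}
Then $d\bar f/dt=\bar P-\|w\|^2$ and $\bar f(0)\le M+L\|w(0)\|$.
Hence Eq.~(\ref{response}) follows if $f$ stays positive when
$M=M_0(1+L\|w(0)\|)$, for some absolute constants $K$ and $M_0$.

Let $\rho(x)=1/\cosh(x/R)$ with $R\ge1$. We have
$|\rho'|,|\rho''|\le\rho/R$, $\int\rho=\pi R$, and $\rho\ge1/2$ on
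$[0,1]$. Also, $\int\rho\, q^2\le CRL\|q\|^2$ for every $L$-periodic
$q$. Here integrals without limits are over the real line. Fix a smooth
probability density $\zeta$ supported in $[0,1]$, and set
\begin{equation}
Y(y,F,t)=\int\frac{\rho(x-y)\,w^2}{(f+F)^3}\,dx,\qquad
\tilde f(y,t)=\int\zeta(x-y)f\,dx .
\end{equation}
We shall choose $R$, $F_*\ge1$, $K$ and $M_0$, in this order, so that
\begin{equation}
f>0,\qquad \tilde f>8F_*,\qquad FY<1/4
\label{boot}
\end{equation}
hold at all positions and times, for all $F\ge F_*$.
At $t=0$ we have $f\ge M$ and $FY\le CRL\|w(0)\|^2/M^2$, so a large
$M_0$ suffices. While $f\ge0$, $FY\to0$ as $F\to\infty$, uniformly in
$y$ and on bounded time intervals. If Eq.~(\ref{boot}) ever fails,
there is therefore a first time at which its non-strict version holds
and one equality is attained. We consider this time and exclude each
equality.

On the interval $I=[y,y+1]$, put $F_I=F_*+\min_If$ and $s=f+F_I$. Then
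$\min_Is\le2F_I$, and
\begin{equation}
\int_I\bigl|(s^{-1/2})_x\bigr|^2dx=\frac14\int_I\frac{w^2}{s^3}\,dx
\le\frac12Y(y,F_I,t)\le\frac1{8F_I}.
\end{equation}
It follows that
$s^{-1/2}\ge(2F_I)^{-1/2}-(8F_I)^{-1/2}=(8F_I)^{-1/2}$ on $I$.
Consequently
\begin{equation}
\max_If\le7F_I,\qquad \int_Iw^2dx\le256F_I^2 .
\label{harnack}
\end{equation}
In particular $8F_*\le\tilde f(y)\le7F_I$, which gives $f\ge F_*/7$
and excludes the first equality. If $\tilde f(y)=8F_*$, then
$F_I\le9F_*$. Integrating Eq.~(\ref{height}) against $\zeta$ and using
Eq.~(\ref{harnack}), we obtain $\partial_t\tilde f(y)\ge K-CF_*^2$.
This is positive for large $K$, which excludes the second equality.

For the third, fix $y$ and $F\ge F_*$. Write $\rho$ for $\rho(x-y)$,
and put $s=f+F$, $p=w/s$ and $\omega=\rho/s^3$. Up to
Eq.~(\ref{Yineq}), $C$ is independent of $R$, $F_*$, $K$ and $M_0$.
The nonlinear terms of Eqs.~(\ref{forced}) and (\ref{height})
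contribute $\int\rho\,[-\frac43(w^3)_x/s^3+3p^4]$ to $\partial_tY$.
After an integration by parts, we find
\begin{equation}
\partial_tY=\int\Bigl(\frac43\rho'p^3-\rho p^4\Bigr)
+\int\rho\Bigl(\frac{2wr}{s^3}-\frac{3Pw^2}{s^4}\Bigr)+\Lambda,
\label{Ydot}
\end{equation}
where
\begin{equation}
\Lambda=\int\omega\bigl[-2w(w_{xx}+w_{xxxx})+3pw(w_x+w_{xxx})\bigr].
\end{equation}
By Young's inequality, the first integral in Eq.~(\ref{Ydot}) is at
most $-\frac12\int\rho p^4+C/R^3$. The second is at most
$\int\rho r^2/(3Ps^2)\le CR/F^2$.

In $\Lambda$ we write the two highest-order terms as
$-\int[2(\omega w)_{xx}+3(\omega pw)_x]w_{xx}$. Direct differentiation
gives
\begin{equation}
|\omega_xw_x|+|\omega_{xx}w|+|(\omega pw)_x|
\le C\omega\bigl[(1+p^2)|w|+(1+|p|)|w_x|\bigr],
\end{equation}
and hence
\begin{equation}
\Lambda\le\int\omega
\bigl[-w_{xx}^2+C(1+p^2)w_x^2+C(1+p^4)w^2\bigr].
\label{Lambda}
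\end{equation}
Divide the line into unit intervals $I$. On each, put
$\rho_I=\max_I\rho$, $s_I=\min_Is$ and $z=w/s_I$. Since
$s_I\ge\max(F,F_I)$, Eq.~(\ref{harnack}) gives $s\le8s_I$ and
$\int_Iz^2\le256$. Moreover $|p|\le|z|$ and $\rho\ge\rho_I/e$ on $I$.
The contribution of $I$ to Eq.~(\ref{Lambda}) is thus at most
\begin{equation}
\frac{\rho_I}{s_I}\int_I
\bigl[-C^{-1}z_{xx}^2+C(1+z^2)z_x^2+C(1+z^4)z^2\bigr]dx .
\label{cell}
\end{equation}
With $B^2=1+\int_Iz_{xx}^2$, the interpolation inequalities on $I$
give $\int_Iz_x^2\le CB$ and $\max_Iz^2\le CB^{1/2}$. The integral in
Eq.~(\ref{cell}) is then at most $-C^{-1}(B^2-1)+CB^{3/2}$, which is
bounded above. Summing over $I$, we obtain $\Lambda\le CR/F$.

Finally, the Schwarz inequality gives $(FY)^2\le\pi R\int\rho p^4$.
Altogether,
\begin{equation}
\partial_tY\le-\frac{(FY)^2}{2\pi R}+\frac{C}{R^3}+\frac{CR}{F_*}.
\label{Yineq}
\end{equation}
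If we take $R$ large and then $F_*$ large, the right-hand side is
negative at $FY=1/4$. This excludes the third equality and proves
Eq.~(\ref{response}).


We return to Eq.~(\ref{model}). In the frame moving with velocity
$2\bar v(t)$, the field $w=v-\bar v$ obeys Eq.~(\ref{forced}) with
$r=-\beta\epsilon^2[w+\kappa(u-\bar u)]$. The change of frame does not
affect the norms. Put $\xi=\eta(v-\bar v)$, so that
$\eta\|r\|\le\beta\epsilon^2(\|\xi\|+\kappa\|U\|)$. We multiply
Eq.~(\ref{response}) by $\eta^2\epsilon^2$ and use
$\epsilon^2\le\epsilon^2L\le\eta\le1$. For all
$0\le\tau_0<\tau_1$, this gives
\begin{equation}
\int_{\tau_0}^{\tau_1}\|\xi\|^2d\tau\le C\delta^2
\Bigl[1+\|\xi(\tau_0)\|
+\int_{\tau_0}^{\tau_1}(1+\|U\|^2+\|\xi\|^2)\,d\tau\Bigr]
\label{key}
\end{equation}
with $\delta=\eta$. From now on, constants may depend on $\beta$,
$\kappa$ and $\mu$, and $\delta$ is taken small.

In the original frame, the remaining equations are exactly
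\begin{equation}
U_\tau=G+Z+\xi,\qquad Z_\tau=-(\beta-\kappa)Z+\kappa\bar G,
\label{slow}
\end{equation}
where $G=\mu U_{XX}+U-U^3-\kappa\bar U$ is minus the gradient of $E$.
They imply
\begin{equation}
\frac{d{\cal E}}{d\tau}
=-\|G\|^2-\frac{\beta-\kappa}{\kappa}Z^2-\overline{G\xi}.
\label{lyap}
\end{equation}
For $\xi=0$, Eq.~(\ref{slow}) is the shadow system of the
FitzHugh-Nagumo equation, which is usually obtained by sending the
inhibitor diffusion to infinity \cite{Nishiura,Yanagida}. Its
stationary layers and their oscillations are studied in
Ref.~\cite{EMM}. Lyapunov functionals of this kind are known
\cite{CJM}, and the $\phi_n$ are the classical Allen-Cahn profiles
\cite{CI}. We include proofs of the facts about $E$ that we need.

First, for any $\kappa\ge1$, the critical points of $E$ are exactly
the translates of $\phi_0,\dots,\phi_N$. A critical point solves
$\mu U''+U-U^3=\alpha$ with $\alpha=\kappa\bar U$, and the only
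constant one is zero. Suppose that $U$ is not constant and $\alpha>0$.
Then $U$ oscillates around the middle root $U_c\in(0,1/\sqrt3)$ of
$U_c-U_c^3=\alpha$. The displacement $y=U-U_c$ obeys
$\mu y''=-\Psi'(y)$, where
\begin{equation}
\Psi(0)=0,\qquad \Psi'(y)=y\,q(y),\qquad q(y)=1-3U_c^2-3U_cy-y^2,
\end{equation}
and $q>0$ on the orbit. Let $y_-<0<y_+$ be the two points of the orbit
with $\Psi=h$. Since $\Psi(y)<\Psi(-y)$ for $y>0$, we have
$y_+>|y_-|$, and so $q(y_+)<q(y_-)$. The speed $|y'|$ is the same at
the two points. Integrating over one period, we find
\begin{equation}
\oint y\,dX=2\int_0^{h_{\max}}
\Bigl[\frac1{q(y_+)}-\frac1{q(y_-)}\Bigr]\frac{dh}{|y'|}>0 .
\end{equation}
Thus $\alpha=\kappa\bar U>U_c>\alpha$, a contradiction. The case
$\alpha<0$ is symmetric. For $\alpha=0$, the non-constant periodic
solutions are the translates of the elliptic functions in
Eq.~(\ref{profile}). Their period increases from $2\pi\sqrt\mu$ to
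infinity, with positive derivative in $m$. This proves the assertion.

For $\mu<1$, the minimum of $E$ on $H^1$ is attained, and a small
multiple of $\cos X$ shows that it is negative. It is not attained at
$\phi_n$ with $n\ge2$, because $\phi_n(X/n)$ has lower energy. Hence
$\phi_1$ is a minimizer, and $E_1(\mu)$ is strictly increasing in
$\mu<1$. The ordering of the levels follows from
$E_n(\mu)=E_1(n^2\mu)$.

Second, for $\kappa>1$ the Hessian
$H\chi=-\mu\chi''+(3\phi_n^2-1)\chi+\kappa\bar\chi$ has no null
vectors other than multiples of $\phi_n'$. For $n=0$, its eigenvalues
$\kappa-1$ and $\mu j^2-1$ $(j\ge1)$ are nonzero. For $n=1$, we have
$\overline{\chi H\chi}\ge(\kappa-1)\bar\chi^2$, because $\phi_1$ is
also a minimizer when $\kappa=1$. A null vector thus has zero mean.
The same is true for $n\ge2$: we average the null vector over shifts
by multiples of $2\pi/n$ and apply the case $n=1$ with $n^2\mu$ in
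place of $\mu$. For $n\ge1$, a null vector therefore solves
$\mu\chi''=(3\phi_n^2-1)\chi$. One solution is $\phi_n'$. A second is
the derivative of the elliptic function with respect to $m$, which is
unbounded because the period has nonzero derivative.

These two facts imply that for every smooth $U$ there is a critical
point $\psi$ with
\begin{equation}
\|U-\psi\|^2+|E[U]-E[\psi]|\le C\|G\|^2 .
\label{loj}
\end{equation}
Indeed, from $-\overline{GU}=2E+\overline{U^4}/2$ and
\begin{equation}
E\ge\frac\mu2\|U_X\|^2+\|U\|^2-\frac94
\label{coercive}
\end{equation}
we obtain $\|U\|_{H^1}^2+|E|\le C(1+\|G\|^2)$. This gives
Eq.~(\ref{loj}) with $\psi=0$ when $\|G\|$ is bounded away from zero.
As $\|G\|\to0$, $U$ is bounded in $H^2$, and by compactness it
approaches the critical set in $H^1$. Let $\psi$ be a nearest critical
point in $L^2$, so that $\chi=U-\psi$ is orthogonal to $\psi'$. Then
$\|H\chi\|\ge C^{-1}\|\chi\|_{H^1}$, while $\|G+H\chi\|$ and
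$|E[U]-E[\psi]|$ are $O(\|\chi\|_{H^1}^2)$. This proves
Eq.~(\ref{loj}).


We can now follow an arbitrary solution. Put $Q=\|G\|^2+Z^2$ and
$\Delta=\min_n|{\cal E}-E_n|$. Equation (\ref{loj}) gives
$\Delta\le CQ$, so Eq.~(\ref{lyap}) yields
\begin{equation}
\frac{d{\cal E}}{d\tau}\le-\gamma(Q+\Delta)+\|\xi\|^2
\label{scalar}
\end{equation}
with a constant $\gamma>0$.

Let $S_j=\int_j^{j+1}\|\xi\|^2d\tau$, and let $e_j$ be the positive
part of ${\cal E}$ at $\tau=j$. Since all $E_n\le0$, we have
$\Delta\ge{\cal E}$, and thus $e_{j+1}\le e^{-\gamma}e_j+S_j$. On
$[j,j+2]$, Eqs.~(\ref{coercive}) and (\ref{scalar}) give
$\|U\|^2\le e_j+S_j+S_{j+1}+9/4$. In Eq.~(\ref{key}) we take
$\tau_1=j+2$ and a time $\tau_0\in[j,j+1]$ with
$\|\xi(\tau_0)\|^2\le S_j$. After absorbing $S_{j+1}$ into the
left-hand side, we find $S_{j+1}\le C\delta^2(1+e_j+S_j)$. Therefore
$h_j=e_j+e^{\gamma}S_j$ satisfies
\begin{equation}
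h_{j+1}\le(e^{-\gamma}+C\delta^2)h_j+C\delta^2 ,
\end{equation}
and $h_j\le C\delta^2$ for all large $j$. It follows that there is a
time $\tau_*$ such that
\begin{equation}
\int_J\|\xi\|^2d\tau\le\sigma(1+|J|),\qquad\sigma=C\delta^2,
\label{noise}
\end{equation}
for every interval $J\subset[\tau_*,\infty)$. If ${\cal E}(0)\le0$ and
$\|\xi(0)\|\le1$, then $e_0=0$, and Eq.~(\ref{key}) on $[0,1]$ gives
$S_0\le C\delta^2$. In this case we may take $\tau_*=0$.

Put $\lambda=2\sigma/\gamma$. If $\Delta\ge\lambda$ throughout such an
interval $J$, Eqs.~(\ref{scalar}) and (\ref{noise}) show that the
increment of ${\cal E}$ over $J$ is at most $\sigma(1-|J|)$. This has
two consequences. Since ${\cal E}$ is bounded below, there is an $n$
such that $|{\cal E}-E_n|<\lambda$ at arbitrarily late times. Also,
after $\tau_*$, ${\cal E}$ cannot cross upward a band of width
$2\sigma$ in which $\Delta\ge\lambda$. For small $\delta$, both
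components of $\{\lambda\le|{\cal E}-E_n|\le\lambda+2\sigma\}$ are
such bands. The lower band gives ${\cal E}>E_n-\lambda-2\sigma$ for
all $\tau\ge\tau_*$, which proves Eq.~(\ref{res3}). Together with the
upper band, it gives $|{\cal E}-E_n|\le C\delta^2$ at all late times.

Equation (\ref{scalar}) now shows that $\int_JQ\,d\tau\le C\delta^2$
on every late unit interval $J$. By Eqs.~(\ref{slow}) and
(\ref{noise}), $U$ and $Z$ vary by at most $C\delta$ in norm within
$J$. At some time in $J$ we have $Q\le C\delta^2$. By Eq.~(\ref{loj}),
$U$ is then within $C\delta$ of a critical point whose energy is
within $C\delta^2$ of $E_n$. Since the levels are distinct, this point
is a translate of $\phi_n$. Thus, at all late times,
\begin{equation}
\min_\theta\|U-\phi_n(X-\theta)\|+|Z|\le C\delta,\qquad
\|U(\tau)-U(\tau')\|\le C\delta(1+|\tau-\tau'|).
\label{final}
\end{equation}
We also have $\eta^2\|v\|^2=(Z-\kappa\bar U)^2+\|\xi\|^2$ and
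$\bar\phi_n=0$. With $\delta=\eta$, Eqs.~(\ref{noise}) and
(\ref{final}) give Eqs.~(\ref{res1}) and (\ref{res2}). This completes
the proof.


Although the shape of the pattern is permanent, its position may
wander, and phase diffusion was indeed observed in Ref.~\cite{Sasa}.
Equation (\ref{res2}) shows that the wandering cannot erase the
average as long as $T\ll1/(\eta\epsilon^2)$, however late the
measurement starts. There are also solutions whose average survives as
$T\to\infty$. Equation (\ref{model}) preserves the class in which $u$
and $v$ are both odd, and by Eq.~(\ref{res3}) this class contains
solutions with $n=1$ when $\mu<1$. For such a solution, the $\cos X$
component of $U$ vanishes, so the phase in Eq.~(\ref{final}) satisfies
$|\sin\theta|\le C\eta$. Thus $U$ is within $C\eta$ of $\pm\phi_1$,
and by continuity the sign is eventually fixed. Hence
$\|\langle u\rangle\mp\eta^{-1}\phi_1\|\le C$ for every $T$.

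This order is transmitted to the statistics of the KS field. Averaging
its Fourier component at $k=2\pi/L$, we obtain
\begin{equation}
ik\langle v^2\rangle_k+(b-k^2+k^4)\langle v\rangle_k
=-d\langle u\rangle_k+O(1/T)\qquad(T\to\infty),
\end{equation}
because Eqs.~(\ref{model}), (\ref{res1}) and (\ref{res2}) keep
$v_k(t)$ bounded in time. Since $\langle u\rangle_k$ stays away from
zero, $\langle v\rangle$ and $\langle v^2\rangle$ cannot both become
uniform. The translates of such a solution give a continuum of
distinct inhomogeneous statistical states.


It remains to explain why Eq.~(\ref{old}) differs from
Eq.~(\ref{new}). Let us accept the turbulent viscosity hypothesis, and
replace the current in Eq.~(\ref{model}) by $v^2-D_*\partial_xv$ with
any constant $D_*>0$. We take $\eta=1$, as in Ref.~\cite{Sasa}.
In place of Eq.~(\ref{height}) we may use
\begin{equation}
f_t+f_x^2-D_*f_{xx}=\Phi+L\|r\|\ge0,\qquad\min_xf(x,0)=0 .
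\end{equation}
The maximum principle gives $f\ge0$, and taking the spatial mean gives
$\int_0^t\|w\|^2dt'\le L\|w(0)\|+L\int_0^t\|r\|dt'$. This implies
Eq.~(\ref{key}) with $\delta^2=\epsilon^2L$. The argument after
Eq.~(\ref{key}) used only the smallness of $\delta$. Hence
Eq.~(\ref{final}) and the selection rule
$E_n\le{\cal E}(0)+C\delta^2$ hold for the closed equations, with
$\delta\to0$ as $\epsilon\to0$ at fixed $\epsilon L$.

Thus, at exactly the coefficients of Ref.~\cite{Sasa}, the closed
equations themselves have the threshold (\ref{new}) in this limit, for
every $D_*$. The discrepancy comes from the one-mode truncation. For a
sinusoidal $v$, the term $\partial_x(v^2)$ contains only the second
harmonic and is discarded. It is, however, of order $\epsilon$, while
the terms retained are of order $\epsilon^2$. It carries the inhibitor
around the ring faster than the reaction acts, and so plays the role
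of an infinite diffusion constant. Equation (\ref{old}) may still
describe the linear instability of the homogeneous state, but patterns
of finite amplitude exist beyond it.


In conclusion, we have proved that Sasa's model supports permanent
collective patterns, and we have obtained their profile and threshold
from the equation of motion. The proof applies to every solution, and
it neither assumes nor establishes that the KS field is chaotic. For
the full equation it requires $g/\epsilon^2$ to lie below a constant
that we have not evaluated, so the value $g=\epsilon^2$ is covered only
at the level of the closed equations. It does not exclude weak
patterns of amplitude $O(1)\ll\sqrt{a/g}$ above $D_c$. Our constants
also depend on $\mu$, and the behavior of general solutions as
$\epsilon L\to\infty$ at fixed $D$ remains open.


\end{document}
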